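# Behrend spheres at many real places: the exponent of list decoding, and hypergraphs of girth five

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the generalized Singleton bound for list decoding has the correct exponent for every fixed length, radius and list size, as the alphabet grows. A subpolynomial loss is unavoidable in general. The same construction gives $r$-uniform hypergraphs of girth five with $N^{3/2-o(1)}$ edges for every $r$. We reduce each problem to finitely many forbidden configurations in a linear code over a totally real number field. Each configuration is then excluded by convexity at a suitable real embedding.

## 1. Results

### 1.1 List decoding

Write $[q]=\{1,\dots,q\}$ and let $\Delta$ denote Hamming distance. Let $A_q(n,\rho,L)$ be the largest size of a code in $[q]^n$ with at most $L$ codewords in every Hamming ball of integer radius $\rho$. We fix $n,\rho,L$ and let $q\to\infty$. We assume $0\le\rho<Ln/(L+1)$, since otherwise $A_q\le L$. Put
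$$
k=n-\Big\lfloor \frac{(L+1)\rho}{L}\Big\rfloor,\qquad \rho=Lm+j,\quad 0\le j<L. \tag{1}
$$

The following was known.

- Shangguan and Tamo [2] proved the generalized Singleton bound $A_q\le Lq^k$. Goldberg, Shangguan and Tamo [3] improved the constant for large $n$.
- If $j=0$, then $A_q=\Theta(q^k)$. Indeed, generic Reed–Solomon codes attain $q^k$, by Brakensiek, Gopi and Makam [4].
- If $j\ne0$, $q>L$, and $n$ is large in terms of $L$ and $\rho/n$, then linear codes have size at most $q^{k-1}$ (see [3] and Roth [5]).
- For nonlinear codes, [3] gives the exponent $k-j/L$ in general. For $L=2$ it gives the exponent $k$, using the hypergraphs of Alon and Shapira [6].

The lower bounds in [3] use a reduction to the Brown–Erdős–Sós problem. That reduction also settles some sporadic cases with $k=2$, through [7, 8]. Already for $j=1$, however, reaching exponent $k$ this way requires the open lower-bound conjecture of Alon and Shapira. To our knowledge, for $L\ge3$ the general exponent was only known to lie in $[k-j/L,\,k]$.

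We determine it in all cases, as a consequence of the following theorem.

**Theorem 1.** For all integers $1\le k\le n$ there is $c=c(n)$ such that, for every $q\ge2$, some code $C\subseteq[q]^n$ of size at least $q^ke^{-c\sqrt{\log q}}$ satisfies
$$
\sum_{a=1}^s\Delta(x_a,y)\ \ge\ (s-1)(n-k+1) \tag{2}
$$
for every $s$, all distinct $x_1,\dots,x_s\in C$, and every $y\in[q]^n$.

For $s=2$, inequality (2) says that the minimum distance is at least $n-k+1$, which already forces $|C|\le q^k$. For comparison, the guarantee in [4] for generic Reed–Solomon codes of dimension $k$ has right-hand side $(s-1)(n-k)+1$.

**Theorem 2.** With the notation (1),
$$
q^ke^{-c\sqrt{\log q}}\ \le\ A_q(n,\rho,L)\ \le\ Lq^k .
$$
The lower bound also holds for average-radius list decoding. Moreover, if $\binom{k+j}{j}>L$, then $A_q(n,\rho,L)=o(q^k)$.

The bound $Lq^k$ is that of [2]. For example, $A_q(9,5,3)=q^{3-o(1)}$, whereas the general construction of [3] gives exponent $7/3$.

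When $k\ge L$, we obtain that $A_q=\Theta(q^k)$ if and only if $L\mid\rho$. Also, wherever the linear bound of [3, 5] applies, nonlinear codes beat linear codes by a factor of at least $q^{1-o(1)}$.

### 1.2 Hypergraphs of girth five

A *Berge cycle* of length $\ell\ge2$ consists of distinct vertices $v_1,\dots,v_\ell$ and distinct edges $e_1,\dots,e_\ell$ with $v_t,v_{t+1}\in e_t$, indices modulo $\ell$. Let $g_r(N)$ be the maximum number of edges in an $r$-uniform hypergraph on $N$ vertices with no Berge cycle of length 2, 3 or 4. Choosing one pair from each edge gives a $C_4$-free graph, so $g_r(N)=O(N^{3/2})$.

Lazebnik and Verstraëte [9] proved $g_3(N)\sim N^{3/2}/6$. The bound $N^{3/2-o(1)}$ for all $r$ was asserted in [10] and used in several later papers. Haymaker, Tait and Timmons [11] pointed out that it had no proof. They proved it for $r\in\{4,5,6\}$ and obtained $\Omega(N^{10/7})$ for $r\ge7$.

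**Theorem 3.** For every $r\ge3$ there is $c_r$ such that $g_r(N)\ge N^{3/2}e^{-c_r\sqrt{\log N}}$ for all large $N$.

### 1.3 Hashing and parent identification

A code is *$u$-perfect hashing* if any $u$ codewords have pairwise distinct symbols in some coordinate.

**Corollary 4.** For $u\ge2$ there are $u$-perfect hashing codes in $[q]^n$ of size at least $q^{\lceil n/(u-1)\rceil}e^{-c\sqrt{\log q}}$.

The exponent here is not new. It was recently obtained by Wei and Ge [12], after the exponent-two cases in [13, 14]. The corollary sharpens their loss $q^{o(1)}$ to one of Behrend type.

For $u=\lfloor(t+2)^2/4\rfloor$, such a code with at least $u$ words has the $t$-identifiable parent property [15]. Its size matches the upper bound of Alon and Stav [16] up to the same loss.

### 1.4 Method and credit

The plan resembles that used for the strong multimedia IPP codes of Jiang, Cheng, Miao and Wu [1]. They strengthen a condition on small coalitions to one on sets of every size, and reduce it to forbidden configurations. They then work in a difference-matrix code, where those configurations become linear equations that can be avoided. Inequality (2) is also a condition on sets of every size, and we treat it in a similar way.

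We use Behrend's spheres [17]. Eliminating all message coordinates but one is the approach of [6, 12]. In [12], each position contributes a single coincidence between two words, and the proof uses spanning-tree packings and coefficients of widely separated sizes. In list decoding, many words can coincide in one position.

The new ingredients are Lemma 6, which handles every such pattern, and the use of different real embeddings for different patterns. Theorem 3 also uses Ruzsa's parabola construction [18], in the Ruzsa–Szemerédi framework described in [11].

## 2. Forbidden patterns

Fix $1\le k\le n$. A *dense pattern* consists of an integer $s$ with $2\le s\le n+1$ and sets $I_1,\dots,I_n\subseteq[s]$ such that
$$
\sum_{i=1}^n|I_i|>n+(k-1)(s-1). \tag{3}
$$
There are finitely many dense patterns. Words $x_1,\dots,x_s$ *realize* the pattern if, for each $i$, all the words $x_a$ with $a\in I_i$ have the same $i$th symbol.

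**Lemma 5.** If no dense pattern is realized by distinct codewords of $C$, then (2) holds for every $s$.

*Proof.* Put $D=n-k+1$. A violation of (2) can be written as
$$
\sum_{a=1}^s\big(D-\Delta(x_a,y)\big)>D .
$$
Take a violation with $s$ minimal. Then $s\ge2$, and every summand is a positive integer. Any $D+1$ positive integers have sum greater than $D$, so $s\le D+1\le n+1$.

Let $I_i$ be the set of $a$ such that $x_a$ agrees with $y$ in position $i$. Then
$$
\sum_i|I_i|=sn-\sum_a\Delta(x_a,y)>sn-(s-1)D=n+(k-1)(s-1).
$$
So $x_1,\dots,x_s$ realize a dense pattern. ∎

## 3. Every dense pattern can be made convex

Call $\lambda\in\mathbb R^s$ *convex* if its entries sum to zero and exactly one entry is negative. Such a vector has at least one positive entry. An *open cone* is a nonempty open set closed under multiplication by positive scalars. We write $g_1,\dots,g_n$ for the rows of an $n\times k$ matrix $G$.

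**Lemma 6.** Let $P=(s;I_1,\dots,I_n)$ be a dense pattern and let $\xi\in\mathbb R^k$ be a nonzero row vector. There is an open cone $U(P,\xi)\subseteq\mathbb R^{n\times k}$ with the following property. For each $G\in U(P,\xi)$ there is a convex $\lambda\in\mathbb R^s$ such that
$$
\sum_{a=1}^s\lambda_a\,\xi p_a=0
$$
for all column vectors $p_1,\dots,p_s\in\mathbb R^k$ for which $Gp_1,\dots,Gp_s$ realize $P$.

*Proof.* Choose an invertible matrix $T$ with last row $\xi$. Since $Gp=(GT^{-1})(Tp)$, it suffices to treat $\xi=(0,\dots,0,1)$. Write $G=(H\mid\gamma)$ with $H\in\mathbb R^{n\times(k-1)}$ and $\gamma\in\mathbb R^n$.

*Step 1: eliminating the first $k-1$ coordinates.* For $S\subseteq[s]$, let $W_S(H)$ be the space of real $n\times s$ matrices $w$ satisfying

1. $w_{ia}=0$ unless $a\in I_i\cap S$;
2. $w\mathbf 1=0$;
3. $H^{\mathsf T}w=0$.

Given condition 2, the last column of condition 3 follows from the other columns. Hence, by (3), for every $H$ we have
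$$
\dim W_{[s]}(H)\ge\sum_i|I_i|-n-(k-1)(s-1)>0 .
$$

Each $W_S(H)$ is the solution space of a linear system whose coefficients are polynomials in $H$. Choose $H_0$ at which all $2^s$ systems attain their maximum ranks. This is possible because a finite product of nonzero polynomials, one minor for each system, is nonzero. All these ranks are then constant near $H_0$.

*Step 2: a solution of minimal support.* Choose $S$ minimal under inclusion with $W_S(H_0)\ne0$, and take $0\ne w\in W_S(H_0)$. By minimality, every column of $w$ indexed by $S$ is nonzero. Condition 2 gives $|S|\ge2$. Fix $o\in S$.

We claim that every $z\in\mathbb R^s$ with $wz=0$ is constant on $S$. Let $w'$ be obtained by multiplying column $a$ of $w$ by $z_a-z_o$, for each $a$. Scaling columns preserves conditions 1 and 3. Also
$$
w'\mathbf 1=wz-z_o\,w\mathbf 1=0 .
$$
Column $o$ of $w'$ vanishes, so $w'\in W_{S\setminus\{o\}}(H_0)=0$. The columns of $w$ indexed by $S$ are nonzero, so $z_a=z_o$ for all $a\in S$. This proves the claim.

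*Step 3: choosing the signs.* Define a row vector $\lambda^0$ by
$$
\lambda^0_o=1-|S|,\qquad \lambda^0_a=1\ \ (a\in S\setminus\{o\}),\qquad \lambda^0_a=0\ \ (a\notin S).
$$
By the claim, $\lambda^0$ is orthogonal to $\ker w$, so it lies in the row space of $w$. Choose $\gamma_0\in\mathbb R^n$ with $\gamma_0^{\mathsf T}w=\lambda^0$.

The system defining $W_S(H)$ has constant rank near $H_0$. By Cramer's rule there is therefore a continuous choice of $w(H)\in W_S(H)$ near $H_0$, with $w(H_0)=w$.

Put $\lambda=\gamma^{\mathsf T}w(H)$. This vector vanishes outside $S$, and its entries sum to zero. For $(H\mid\gamma)$ in a small open neighbourhood $V$ of $(H_0\mid\gamma_0)$, its entries on $S$ have the same signs as those of $\lambda^0$. So $\lambda$ is convex.

*Step 4: the relation.* Let $G=(H\mid\gamma)\in V$. Condition 3 and the definition of $\lambda$ give $\sum_i w(H)_{ia}\,g_i=\lambda_a\xi$ for every $a$. If $Gp_1,\dots,Gp_s$ realize $P$, then
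$$
\sum_a\lambda_a\,\xi p_a=\sum_i\sum_{a\in I_i}w(H)_{ia}\,g_ip_a=0,
$$
because $g_ip_a$ is constant for $a\in I_i$ and each row of $w(H)$ sums to zero.

Multiplying $G$ by a positive scalar does not change which tuples realize $P$. So we may take $U(P,\xi)=\bigcup_{\tau>0}\tau V$. ∎

Convex relations have only trivial solutions on a sphere.

**Lemma 7 (Behrend).** Let $u_1,\dots,u_s\in\mathbb R^d$ have equal Euclidean norms. Suppose that $\lambda$ is convex, $\lambda_o<0$, and $\sum_a\lambda_au_a=0$. Then $u_a=u_o$ whenever $\lambda_a>0$.

*Proof.* We have
$$
\sum_{a\ne o}\lambda_a\|u_a-u_o\|^2=2\|u_o\|^2\sum_a\lambda_a-2\Big\langle\sum_a\lambda_au_a,\,u_o\Big\rangle=0,
$$
and every term on the left is nonnegative. ∎

## 4. One matrix for all the cones

The cones from Lemma 6 need not have a common point. A matrix of algebraic integers, however, can have a conjugate in each of them.

Let $K$ be a totally real number field of degree $M$, with ring of integers $\mathcal O$ and embeddings $\sigma_1,\dots,\sigma_M:K\to\mathbb R$. We apply embeddings to vectors and matrices entrywise. It is classical that $(\sigma_1,\dots,\sigma_M)$ maps $\mathcal O$ isomorphically onto a full-rank lattice in $\mathbb R^M$. Put
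$$
\mathcal O(R)=\{\alpha\in\mathcal O:\ |\sigma_\nu(\alpha)|\le R\text{ for all }\nu\}.
$$
Counting lattice points gives constants $c_1,c_2>0$, depending only on $K$, with
$$
c_1R^M\le|\mathcal O(R)|\le c_2R^M\qquad(R\ge1). \tag{4}
$$

**Lemma 8.** Given finitely many open cones in $\mathbb R^h$, there are a totally real number field $K$ and a vector $g\in\mathcal O^h$ such that each cone contains $\sigma(g)$ for some embedding $\sigma$.

*Proof.* Take a totally real field whose degree $M$ is at least the number of cones, for example $\mathbb Q(\cos(2\pi/p))$ for a large prime $p$. List the cones as $U_1,\dots,U_M$, with repetitions if necessary.

The product $U_1\times\dots\times U_M$ is an open cone in $(\mathbb R^h)^M$, so it contains arbitrarily large balls. It therefore contains a point of the full-rank lattice $\{(\sigma_1(g),\dots,\sigma_M(g)):g\in\mathcal O^h\}$. ∎

## 5. Proof of Theorem 1

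We may assume that $q$ is large. For bounded $q$, a single codeword suffices once $c$ is large enough.

**The generator matrix.** Let
$$
\Xi=\Big\{(1,t,\dots,t^{k-1}):\ t=0,1,\dots,(k-1)\tbinom{n+1}{2}\Big\}.
$$
Apply Lemma 8 to the cones $U(P,\xi)$, for all dense patterns $P$ and all $\xi\in\Xi$. We obtain a field $K$ of degree $M$ and a matrix $G\in\mathcal O^{n\times k}$, both depending only on $n$ and $k$. Fix $B\ge1$ with $\sum_l|\sigma(G_{il})|\le B$ for every row $i$ and every embedding $\sigma$.

**The code.** Put $d=\lceil\sqrt{\log q}\rceil$ and define $R$ by
$$
c_2(BR)^M=q^{1/d}.
$$
For large $q$ we have $R\ge1$ and $\log R=O(\sqrt{\log q})$.

Consider the $k\times d$ matrices $X$ with entries in $\mathcal O(R)$. The entries of $XX^{\mathsf T}$ lie in $\mathcal O(dR^2)$. By (4) and the pigeonhole principle, there is a matrix $\Gamma$ for which the set
$$
\mathcal X=\{X\in\mathcal O(R)^{k\times d}:\ XX^{\mathsf T}=\Gamma\}
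$$
has size
$$
|\mathcal X|\ \ge\ \frac{(c_1R^M)^{kd}}{(c_2d^MR^{2M})^{k^2}}\ \ge\ q^k e^{-O(d+\log R)}\ \ge\ q^ke^{-c\sqrt{\log q}} .
$$

Encode $X\in\mathcal X$ as the word $(g_1X,\dots,g_nX)$. Each symbol lies in $\mathcal O(BR)^d$. By (4) this set has at most $q$ elements, so we identify it with a subset of $[q]$. Let $C$ be the resulting set of words.

**No dense pattern occurs.** Suppose that the words of distinct matrices $X_1,\dots,X_s\in\mathcal X$ realize a dense pattern $P$.

For $a\ne b$, the expression $(1,t,\dots,t^{k-1})(X_a-X_b)$ is a nonzero vector-valued polynomial in $t$ of degree at most $k-1$. It vanishes for at most $k-1$ values of $t$. Since $s\le n+1$, some $\xi\in\Xi$ makes $\xi X_1,\dots,\xi X_s$ pairwise distinct.

Choose $\sigma$ with $\sigma(G)\in U(P,\xi)$, and put
$$
u_a=\sigma(\xi X_a)=\xi\,\sigma(X_a)\in\mathbb R^d .
$$
These vectors are pairwise distinct, because $\sigma$ is injective. They have equal norms, because $\|u_a\|^2=\xi\,\sigma(\Gamma)\,\xi^{\mathsf T}$.

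For $a,b\in I_i$ we have $\sigma(g_i)\sigma(X_a)=\sigma(g_i)\sigma(X_b)$. Let $\lambda$ be the convex vector that Lemma 6 provides for $\sigma(G)$. Applying that lemma to each of the $d$ columns gives $\sum_a\lambda_au_a=0$. By Lemma 7, two of the $u_a$ coincide, a contradiction.

**Conclusion.** The pattern with $s=2$ and all $I_i=\{1,2\}$ is dense, since $2n>n+k-1$. So the encoding is injective and $|C|=|\mathcal X|$. Lemma 5 now gives (2). ∎

## 6. Proofs of Theorem 2 and Corollary 4

**The lower bound in Theorem 2.** Take the code of Theorem 1 with $k$ as in (1). Since $n-k+1>(L+1)\rho/L$, any $L+1$ distinct codewords and any $y$ satisfy
$$
\sum_{a=1}^{L+1}\Delta(x_a,y)\ge L(n-k+1)>(L+1)\rho .
$$
Their average distance from $y$ thus exceeds $\rho$, which is average-radius list decodability. In particular, they do not all lie in the ball of radius $\rho$ about $y$.

**The bound $o(q^k)$.** We adapt a counting argument of Ge and Shangguan [7]. It uses the hypergraph removal lemma [19] in the following form.

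> For $h>k\ge2$ and $\varepsilon>0$ there is $\delta>0$ such that every $k$-uniform hypergraph on $N$ vertices containing $\varepsilon N^k$ edge-disjoint $h$-vertex cliques contains at least $\delta N^h$ cliques on $h$ vertices.

Put $h=k+j$ and assume $\binom hk>L$. Since $j<L$, this forces $j\ge1$ and $k\ge2$. By (1), $n=h+(L+1)m$. Let $C$ have at most $L$ codewords in every ball of radius $\rho$. We first observe:

$(*)$ For every $z\in[q]^h$, at most $L$ codewords agree with $z$ in $k$ or more of the first $h$ positions.

Indeed, suppose that $L+1$ codewords do. Split the remaining positions into $L+1$ blocks of size $m$, and extend $z$ by copying the $a$th codeword on the $a$th block. Each of these codewords is then within distance $j+Lm=\rho$ of the extension, a contradiction.

By $(*)$, we can greedily choose $C'\subseteq C$ with $|C'|\ge|C|/L$ such that any two words of $C'$ agree in fewer than $k$ of the first $h$ positions. In particular, $|C'|\le q^k$.

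Form a $k$-uniform hypergraph on $[h]\times[q]$ by placing a clique on $\{(i,x(i)):i\in[h]\}$ for each $x\in C'$. These cliques are edge-disjoint. Since $k\ge2$, every $h$-vertex clique of this hypergraph has one vertex in each part, and so corresponds to a word $z\in[q]^h$.

Suppose that $|C|\ge\varepsilon q^k$ for a fixed $\varepsilon>0$ and arbitrarily large $q$. The removal lemma gives $\Omega(q^h)$ cliques. On the other hand, at most
$$
|C'|\binom{h}{k+1}q^{h-k-1}=O(q^{h-1})
$$
words $z\in[q]^h$ agree with some member of $C'$ in more than $k$ positions. So for large $q$, some clique has its $\binom hk>L$ edges coming from distinct codewords. This contradicts $(*)$. ∎

**Proof of Corollary 4.** Apply Theorem 1 with $k=\lceil n/(u-1)\rceil$, so that $(u-1)(k-1)<n$. Suppose that $u$ distinct codewords have a repeated symbol in every position, and let $y$ consist of such symbols. Then
$$
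\sum_a\Delta(x_a,y)\le(u-2)n<(u-1)(n-k+1),
$$
contradicting (2). ∎

## 7. Proof of Theorem 3

**Slopes.** Apply Lemma 8 to the $r!$ open cones $\{z\in\mathbb R^r:z_{\pi(1)}<\dots<z_{\pi(r)}\}$. We obtain a totally real field $K$ of degree $M$ and distinct $b_1,\dots,b_r\in\mathcal O$ such that every ordering of the $b_i$ occurs under some embedding. Put
$$
B=8\max\Big(1,\ \max_{\sigma,i}|\sigma(b_i)|\Big).
$$

**A sphere in a finite field.** Let $N$ be large, and put $d=\lceil\sqrt{\log N}\rceil$ and $Y=(N/r)^{1/(2d)}$. Then $Y\to\infty$ as $N\to\infty$.

By Landau's prime ideal theorem [20], the number of prime ideals of $\mathcal O$ of norm at most $Y$ is asymptotic to $Y/\log Y$. So there is a prime ideal $\mathfrak p$ of norm $Q\in[Y/2,Y]$. Put $R=Q^{1/M}/(2B)$, which is at least 1 for large $N$. Every nonzero $\alpha\in\mathfrak p$ satisfies $\prod_\sigma|\sigma(\alpha)|\ge Q$. Hence
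$$
\mathfrak p\cap\mathcal O(BR)=\{0\}. \tag{5}
$$

By (4) and the pigeonhole principle, there is a set $\mathcal A\subseteq\mathcal O(R)^d$ on which the sum of the squares of the coordinates is constant, with
$$
|\mathcal A|\ \ge\ \frac{(c_1R^M)^d}{c_2d^MR^{2M}}\ \ge\ Q^de^{-O(\sqrt{\log N})}.
$$
Under every embedding, $\mathcal A$ lies on a sphere centred at the origin.

Let $\mathbb F$ be the degree-$d$ extension of the field $\mathcal O/\mathfrak p$. Reduction modulo $\mathfrak p$ and a choice of basis give an $\mathcal O$-linear map $\mathcal O^d\to\mathbb F$, written $a\mapsto\bar a$. Its kernel consists of the vectors with all coordinates in $\mathfrak p$.

*Lifting property.* Suppose that $\sum_t\mu_t\bar a_t=0$, where there are at most four terms, each $a_t\in\mathcal A$, and each $\mu_t$ is $\pm1$ or a difference $b_i-b_{i'}$. Then $\sum_t\mu_ta_t=0$ in $\mathcal O^d$. Indeed, each coordinate of this sum lies in $\mathfrak p\cap\mathcal O(BR)$, so (5) applies.

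In particular,
$$
(b_i-b_{i'})(\bar a-\bar a')\ne0\qquad\text{for } i\ne i'\text{ and distinct }a,a'\in\mathcal A. \tag{6}
$$

**The hypergraph.** The vertex set is $[r]\times\mathbb F^2$, of size $rQ^{2d}\le N$. We add isolated vertices to reach $N$. For $x\in\mathbb F^2$ and $a\in\mathcal A$, take the edge
$$
e(x,a)=\big\{\big(i,\ x+b_i(\bar a,\bar a^2)\big):\ i\in[r]\big\}.
$$
By (6), any two vertices of an edge determine $a$, and then $x$. So the number of edges is
$$
Q^{2d}|\mathcal A|\ \ge\ N^{3/2}e^{-O(\sqrt{\log N})}.
$$

**There is no short cycle.** Suppose there is a Berge cycle of length $\ell\in\{2,3,4\}$, with vertices $v_t=(i_t,z_t)$ and edges $e(x_t,a_t)$.

Consecutive vertices are distinct and lie in a common edge, so $i_t\ne i_{t+1}$. Consecutive edges are distinct and share a vertex, so $a_t\ne a_{t+1}$. Summing $z_{t+1}-z_t$ around the cycle gives
$$
\sum_{t=1}^{\ell}(b_{i_{t+1}}-b_{i_t})(\bar a_t,\bar a_t^2)=0. \tag{7}
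$$

*Case 1: the $i_t$ are all distinct.* This is automatic if $\ell\le3$. The first coordinate of (7) lifts to
$$
\sum_t(b_{i_{t+1}}-b_{i_t})a_t=0 .
$$
Choose $\sigma$ with $\sigma(b_{i_1})<\dots<\sigma(b_{i_\ell})$. Under $\sigma$, the coefficients sum to zero, the first $\ell-1$ are positive, and the last is negative. Lemma 7 gives $a_1=a_\ell$, a contradiction.

*Case 2: $\ell=4$ and some index is repeated.* After rotating the cycle, we may assume $i_1=i_3$. Put $\alpha=b_{i_2}-b_{i_1}$ and $\beta=b_{i_4}-b_{i_1}$. Then (7) reads
$$
\alpha(\bar a_1-\bar a_2)=\beta(\bar a_4-\bar a_3),\qquad
\alpha(\bar a_1^2-\bar a_2^2)=\beta(\bar a_4^2-\bar a_3^2).
$$
Both sides of the first equation are nonzero by (6). Dividing the second equation by the first gives $\bar a_1+\bar a_2=\bar a_3+\bar a_4$. By the lifting property,
$$
\alpha(a_1-a_2)=\beta(a_4-a_3),\qquad a_1+a_2=a_3+a_4. \tag{8}
$$

If $i_2=i_4$, then $\alpha=\beta\neq0$, and (8) gives $a_1=a_4$, a contradiction.

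Otherwise, choose $\sigma$ with $0<\sigma(\alpha)<\sigma(\beta)$, and put $u_t=\sigma(a_t)$. The $u_t$ have equal norms and $u_1+u_2=u_3+u_4$. The parallelogram law gives $\|u_1-u_2\|=\|u_4-u_3\|$, and this value is nonzero. Taking norms in the first equation of (8) now gives $\sigma(\alpha)=\sigma(\beta)$, a contradiction. ∎

## 8. What remains open

Theorems 2 and 3 determine the exponents, but not the subpolynomial factors. In particular, we do not decide whether $A_q=\Theta(q^k)$ when $j\ne0$ and $\binom{k+j}{j}\le L$, nor whether $g_r(N)=\Theta(N^{3/2})$ for $r\ge4$. We have not optimized $c(n)$, so Theorem 1 is useful only when $q$ is large in terms of $n$.
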